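\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Additive Lelong numbers and finite generation]
{Additive generalized Lelong numbers and effective finite generation}
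\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berndtsson and Lagerberg attach to a plurisubharmonic weight $\psi$ a generalized Lelong number $\nu_\psi$, defined by integrability against $e^{-2\psi}$. We determine all such numbers that are additive. They are the Kiselman numbers of those weighted embeddings whose tangent cone is log terminal with alpha invariant at least one. This answers a question of Lagerberg. The main theorem is that the graded algebra of an additive $\nu_\psi$ is generated in degrees at most $(n+1)n^n$ divided by its volume. It holds on every analytic log terminal germ of dimension $n$, and is proved by $L^2$ estimates, without the minimal model program. We deduce an effective form of the finite generation theorem for minimizers of the normalized volume, and explicit bounds for K-semistable cones and for anticanonical rings of Fano varieties.
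\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(X,o)$ is a log terminal germ of a complex space of dimension $n\geq1$. This means that $X$ is normal, that some power $K^r$ of the canonical bundle of $X_\reg$ has a nowhere vanishing holomorphic section $\omega$, and that $\mu_X=|\omega|^{2/r}$ has finite mass. The basic case is $(\C^n,0)$ with Lebesgue measure $dV$. We write $\OO$ for the local ring and $\fm$ for its maximal ideal. Plurisubharmonic (psh) functions are not identically $-\infty$, integrability is meant near $o$, and $C$ is a constant whose value may change. A \emph{weight} is a psh germ $\psi$ such that $e^{-2(1+\tau)\psi}$ is $\mu_X$-integrable for some $\tau>0$.

Our aim is to find out which Lelong numbers can be defined by the convergence of an integral. The answer rests on a finite generation theorem with an explicit bound, Theorem \ref{main}. Section \ref{sec:prop} collects elementary properties and the $L^2$ theorems we use, and Section \ref{sec:fg} proves the main theorem. In Section \ref{sec:bergman} we pass from holomorphic to psh functions. Section \ref{sec:cone} contains the classification and the case of Kiselman's number, and Section \ref{sec:min} the applications to K-stability.

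We start from the definition proposed by Berndtsson \cite{Be} and developed on $\C^n$ by Lagerberg \cite{La}.

\begin{df}
The \emph{generalized Lelong number} of $u$ with respect to a weight $\psi$ is
$$\nu_\psi(u)=\inf\{s>0: e^{-2u/s-2\psi}\text{ is $\mu_X$-integrable}\}.$$
We call $\nu_\psi$ \emph{additive} if $v(f):=\nu_\psi(\log|f|)$ satisfies $v(fg)=v(f)+v(g)$ for all nonzero $f,g\in\OO$.
\end{df}

For $\psi=0$ this is the integrability index, the inverse of the singularity exponent $c_X(u)$. Berndtsson showed that on $\C^n$ the weight $(n-1)\log|z|$ gives the classical Lelong number. Other generalizations of the Lelong number are the masses of Demailly \cite{D87} and the relative types
$$\sigma(u,\varphi)=\sup\{c\geq0: u\leq c\varphi+O(1)\}$$
of Rashkovskii \cite{Ra}. For a vector $a$ with positive entries, the type relative to
$$\varphi_a=\max_i a_i^{-1}\log|z_i|$$
is the directed Lelong number of Kiselman \cite{Ki}. Lagerberg's paper ends by asking whether Kiselman's number equals $\nu_\psi$ for some $\psi$, and one can ask the same for the numbers of Demailly and Rashkovskii. Now $\nu_\psi$ is subadditive, while Demailly's numbers are additive and relative types are superadditive. All of these questions therefore concern additive $\nu_\psi$.

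If $\nu_\psi$ is additive, then $v$ is a valuation (Lemma \ref{val}). For a valuation $v$ on $\OO$, positive on $\fm$, we put $\fa_t=\{v\geq t\}$, $\fa_{>t}=\{v>t\}$ and
$$\gr_v\OO=\bigoplus_{t\geq0}\fa_t/\fa_{>t},\qquad
\vol(v)=\limsup_{t\to\infty}\frac{n!}{t^n}\dim\OO/\fa_t .$$

\begin{thm}\label{main}
If $\nu_\psi$ is additive, then $0<\vol(v)<\infty$, and $\gr_v\OO$ is generated by finitely many elements of degree at most
$$\frac{(n+1)\,n^n}{\vol(v)}.$$
\end{thm}

No regularity of $\psi$ is assumed. The dependence on $\vol(v)$ is optimal (Example \ref{sharp}), but we make no such claim for the factor $(n+1)n^n$.

A \emph{weighted embedding} is an embedding $(X,o)\subset(\C^N,0)$ together with real weights $a_1,\dots,a_N>0$. Its \emph{tangent cone} $X_0$ is defined by the terms of lowest weighted degree of the functions vanishing on $X$. If $X_0$ is reduced, irreducible and log terminal at $0$, we set
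$$A=c_{X_0}(\varphi_a),\qquad \alpha=\inf_G\ \deg G\cdot c_{X_0}(\log|G|),$$
where $G$ runs over the nonconstant weighted homogeneous functions on $X_0$. This is Tian's alpha invariant of the cone.

\begin{df}
A weighted embedding is \emph{special} if $X_0$ is reduced, irreducible and log terminal, and $\alpha\geq1$.
\end{df}

\begin{thm}\label{class}
If $\nu_\psi$ is additive, there is a special weighted embedding such that $\nu_\psi(u)=\sigma(u,\varphi_a)$ for every psh $u$. Conversely, for every special weighted embedding, $\sigma(\cdot,\varphi_a)$ is additive and equals $\nu_\psi$ with $\psi=(A-1)\varphi_a$.
\end{thm}

\begin{cor}\label{kis}
On $\C^n$, Kiselman's number in the direction $a$ is of the form $\nu_\psi$ if and only if $\min a_i\geq1$. In that case one can take $\psi=(a_1+\dots+a_n-1)\varphi_a$.
\end{cor}

On a singular germ the role of the order of vanishing is played by the minimizer of Li's normalized volume \cite{Li}. We use its description by Liu \cite{Liu}. For a decreasing family of $\fm$-primary ideals with $\fb_t\fb_{t'}\subset\fb_{t+t'}$, define $\vol(\fb_\bullet)$ as above and put $c(\fb_\bullet)=\sup_t t\,c_X(\log|\fb_t|)$. Here $|\fb_t|$ is the largest modulus in a finite set of generators. The \emph{local volume} $\widehat V$ of $X$ is the infimum of $c(\fb_\bullet)^n\vol(\fb_\bullet)$ over all families with $c(\fb_\bullet)<\infty$. A valuation of positive volume is \emph{minimizing} if its family $\fa_\bullet$ attains the infimum. On an algebraic germ such a valuation exists \cite{Bl,Liu}.

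\begin{thm}\label{min}
Let $v$ be minimizing, and scaled so that $c(\fa_\bullet)=n$. Then $\gr_v\OO$ is finitely generated. Lifts of a minimal set of homogeneous generators define a special weighted embedding in $\C^N$, for which
$$\nu_{(n-1)\varphi_a}=\sigma(\cdot,\varphi_a),\qquad 1\leq a_i\leq \frac{(n+1)n^{2n}}{\widehat V}.$$
Moreover, $X_0$ is an affine variety of degree at most $(n+1)^nn^{2n^2-n}\,\widehat V^{\,1-n}$, and $N\leq\deg X_0+n-1$.
\end{thm}

So Berndtsson's theorem holds on singular germs with the same coefficient $n-1$. Applying Theorems \ref{main} and \ref{class} to cones also gives a global statement.

\begin{cor}\label{fano}
Let $Y$ be a log terminal Fano variety of dimension $d$, let $\alpha(Y)$ be its alpha invariant, and put $\alpha=\min(1,\alpha(Y))$. Then $\bigoplus_k H^0(Y,-kK_Y)$ is generated in degrees at most
$$\frac{(d+2)(d+1)^{d+1}}{\alpha^d\,(-K_Y)^d}.$$
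\end{cor}

The closest earlier results are the higher rank finite generation theorems of Liu, Xu and Zhuang \cite{LXZ} and of Xu and Zhuang \cite{XZ}. For algebraic germs, \cite{XZ} proves that the minimizer has a finitely generated graded algebra, whose cone is then K-semistable by \cite{LX}. It also characterizes, through special complements, the valuations with a log terminal tangent cone. Additivity is an analytic relative of that condition. Qualitative boundedness is due to Xu and Zhuang \cite{XZ2} in the situation of Theorem \ref{min}, and to Jiang \cite{Ji} in that of Corollary \ref{fano}. These works rely on the minimal model program, and most of them allow boundary divisors, which we do not discuss. Luo and Polstra \cite{LP} have related effective bounds for local rings in terms of the $F$-signature. To our knowledge the new points here are the explicit degree bounds, the validity on non-algebraic germs, and the classification of additive $\nu_\psi$.

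A neighbouring theory concerns integrability against $|f|^2e^{-2\psi}$. It leads to the valuations computing jumping numbers \cite{JM,Xu} and to the Zhou valuations of \cite{BGMY}. According to the recent preprint \cite{ZV} these are exactly the quasi-monomial valuations, whose graded algebras need not be finitely generated.

The main step in our proof is to show that along every arc the ratio between the order of vanishing and $v$ is minimized by a function of small value. Starting from an almost minimizing function of large value, we build an auxiliary function of high multiplicity along the arc, with control on its lowest term. We then use it as a weight in a $\bar\partial$-problem, in the manner of H\"ormander and Bombieri. The auxiliary function comes from a pivoting procedure familiar from Hermite--Pad\'e approximation and from K\"otter's interpolation algorithm \cite{Kt}. The last step is Skoda's division theorem, whose use for finite generation was advocated by Siu \cite{Siu}.

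\section{First properties and $L^2$ tools}\label{sec:prop}

We fix a weight $\psi$ and write $\mu=e^{-2\psi}\mu_X$, $\nu=\nu_\psi$ and $v(f)=\nu(\log|f|)$, with $v(0)=\infty$. The definition of $\nu$ makes sense for all measurable functions that are finite almost everywhere. Let $\ord f$ be the largest $k$ with $f\in\fm^k$.

\begin{lma}\label{basic}
The following hold.
\begin{enumerate}
\item $\nu(cu)=c\nu(u)$ for $c>0$, and $u\leq u'+O(1)$ implies $\nu(u)\geq\nu(u')$.
\item $\nu(u+u')\leq\nu(u)+\nu(u')$ and $\nu(\min(u,u'))\leq\max(\nu(u),\nu(u'))$.
\item If $e^{2u-2u'}$ is $\mu$-integrable, then $\nu(u')\leq1+\nu(u)$.
\item $\nu(u)<\infty$ for psh $u$, and $1\leq v(f)\leq C\ord f$ for all $f\in\fm\setminus\{0\}$.
\end{enumerate}
\end{lma}

\begin{proof}
(1) is clear. (2) follows from H\"older's inequality and $e^{-\min(u,u')}\leq e^{-u}+e^{-u'}$. For (3), write $u'=(u'-u)+u$.

(4): The zero set of $f$ meets $X_\reg$ arbitrarily near $o$, so $v(f)\geq1$. Take a projective resolution $\pi$ such that $\pi^{-1}(o)$ is a simple normal crossing divisor $\bigcup E$ and $\mu_X$ has locally monomial density. By H\"older's inequality, the pull-back of $\mu$ has an $L^p$ density for some $p>1$. Skoda's inequality \cite{Sk72} then bounds $\nu(u)$ by a constant times the largest Lelong number of $u\circ\pi$ on $\pi^{-1}(o)$.

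Write the divisor of $f\circ\pi$ as $\sum k_EE+D$, where $D$ contains no $E$. Then $D|_E$ is effective of degree at most $C\max k_E$, and this bounds its multiplicity at every point. Finally $k_E\leq C\ord f$ by Izumi's theorem \cite{Iz}.
\end{proof}

\begin{lma}\label{val}
Suppose that $\nu$ is additive. For all $f_1,\dots,f_k\in\fm\setminus\{0\}$ we have
$$\nu\big(\max_i v(f_i)^{-1}\log|f_i|\big)=1 .$$
Moreover $v$ is a valuation, it takes finitely many values below any bound, and $0<\vol(v)<\infty$.
\end{lma}

\begin{proof}
Put $u_i=\log|f_i|/v(f_i)$. The identity $\nu(\sum c_i\log|f_i|)=\sum c_iv(f_i)$ holds for positive rational $c_i$, and hence by monotonicity for positive real $c_i$. Since $\sum u_i\geq\max u_i+(k-1)\min u_i$, we get
$$k=\nu\Big(\sum u_i\Big)\leq\nu(\max u_i)+k-1 .$$
Also $\nu(\max u_i)\leq\nu(u_1)=1$, and the first claim follows. The inequality
$$\log|f_1+f_2|\leq\min(v(f_1),v(f_2))\max(u_1,u_2)+O(1)$$
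now shows that $v$ is a valuation. By Lemma \ref{basic}(4) we have $\ord\leq v\leq C\ord$, which gives the rest.
\end{proof}

\begin{ex}
On $\C^n$, Skoda's and H\"older's inequalities give $v\leq(1+1/\tau)\ord$. The bound in Theorem \ref{main} is then at most $(n+1)n^n(1+1/\tau)^n$.
\end{ex}

We shall use three standard theorems. In each of them $M$ is a Stein manifold, and $\varrho$ is a measure of the form $e^{-2\phi}dV$, with $\phi$ psh, in every coordinate chart.

\smallskip\noindent\textbf{H\"ormander's theorem} \cite{D82}. Let $\theta$ be smooth and psh, let $\chi\in C^\infty(\mathbb R)$ be locally constant outside $[-1,0]$, and let $\eta>0$. If $\varrho\{-1\leq\theta\leq0\}<\infty$, then $\bar\partial\xi=\bar\partial(\chi\circ\theta)$ has a solution with
$$\int|\xi|^2(1+e^{2\theta})^{-\eta}d\varrho<\infty .$$
Indeed, $i\partial\bar\partial\log(1+e^{2\theta})$ dominates a positive multiple of $i\partial\theta\wedge\bar\partial\theta$ where $-1\leq\theta\leq0$.

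\smallskip\noindent\textbf{The Ohsawa--Takegoshi theorem} \cite{OT,GZ1}. Let $s$ be holomorphic, with $|s|\leq1$ and $ds\neq0$ on $M_0=\{s=0\}$. Let $\varrho_0$ be the measure $\varrho/dV(s)$ on $M_0$, and let $0<\eta\leq1$. Every holomorphic $g\in L^2(\varrho_0)$ has a holomorphic extension $\tilde g$ with
$$\int_M|\tilde g|^2|s|^{-2+2\eta}d\varrho\leq C_\eta\int_{M_0}|g|^2d\varrho_0 .$$

\smallskip\noindent\textbf{Skoda's division theorem} \cite{Sk78,D82}. Let $\dim M=n$ and $\eps>0$. Let $f_1,\dots,f_k$ be holomorphic without common zeros, let $\phi_1,\dots,\phi_k$ be smooth and psh, and put $e^{2\Phi}=\sum|f_i|^2e^{2\phi_i}$. If $g$ is holomorphic and $\int|g|^2e^{-2(n+1+\eps)\Phi}d\varrho<\infty$, then $g=\sum f_ih_i$ with $h_i$ holomorphic and
$$\int|h_i|^2e^{-2\phi_i-2(n+\eps)\Phi}d\varrho<\infty .$$
This is the theorem on surjective bundle maps, applied to the trivial bundle with the Nakano semipositive metric $\sum|h_i|^2e^{-2\phi_i}$.

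\smallskip
On a normal Stein space we apply these theorems after removing the zero set of a holomorphic function that vanishes on the singular locus. The holomorphic functions so obtained are locally square integrable on the regular part. Hence they extend to the regular part, and then by normality to the whole space. We do this without further comment.

\section{The finite generation property of additive Lelong numbers}\label{sec:fg}

In this section $\nu$ is additive and $T=n^n/\vol(v)$. By an \emph{arc} we mean a holomorphic germ $\gamma:(\C,0)\to(X,o)$ with $\gamma(s)\in X_\reg\setminus\{o\}$ for $s\neq0$. We fix an arc and put
$$w(f)=\ord_0(f\circ\gamma),\qquad m=\inf_{f\in\fm\setminus\{0\}}\frac{w(f)}{v(f)} .$$
By Lemma \ref{basic}(4) we have $0<m<\infty$.

\begin{prop}\label{arc}
There is $p\in\fm$ with $v(p)\leq T$ and $w(p)=m\,v(p)$.
\end{prop}

Fix $0<\lambda<m$. We shall separate $o$ from $\gamma(s)$ by a function that is not too large on the region where each $f$ has size at most $|s|^{\lambda v(f)}$. One of its Laurent coefficients in $s$ will be $p$.

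Let $\K=\C\{s\}[s^{-1}]$. Let $\Lambda\subset\OO\otimes_\C\K$ be the ring of finite sums
$$\sum c_i(s)h_i,\qquad \ord_0c_i\geq-\lambda v(h_i).$$

\begin{lma}\label{interp}
Let $f\in\fm$ with $w(f)<\infty$. Put $q=v(f)$, $k=\lceil nq\rceil$, $L=\dim\OO/\fa_q$ and $D=\binom{n+k-1}{n}$. There are $h\in\Lambda$, an integer $\beta$ and $\ell\in[0,q)$ such that:
\begin{enumerate}
\item $h(\cdot,s)$ vanishes to order at least $k$ at $\gamma(s)$ for all small $s\neq0$;
\item $h=s^\beta G+h'$, where $G\in\fa_\ell\otimes\C\{s\}$, $v(G(\cdot,0))=\ell$ and $h'\in\fa_{>\ell}\otimes\K$;
\item $0\leq\beta+\lambda\ell\leq1+\frac DL\,(w(f)-\lambda q+1)$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose $e_1,\dots,e_L$, ordered by increasing value, whose initial forms are a basis of $\bigoplus_{t<q}\fa_t/\fa_{>t}$. Put $\hat e_j=s^{-\lfloor\lambda v(e_j)\rfloor}e_j\in\Lambda$. Modulo $\fa_q\otimes\K$, every element of $\Lambda$ is uniquely of the form $\sum c_j\hat e_j$ with $c_j\in\C\{s\}$. To $L$ elements of $\Lambda$ we can therefore attach a determinant in $\C\{s\}$.

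Since $w(f)\geq mq>\lambda q$, the function
$$\hat f=s^{-\lfloor\lambda q\rfloor}\big(f-f(\gamma(s))\big)$$
lies in $\Lambda$. As $f\in\fa_q$, multiplication by $\hat f$ multiplies the vector $(c_j)$ by $-s^{-\lfloor\lambda q\rfloor}f(\gamma(s))$. This factor has order between $0$ and $w(f)-\lambda q+1$.

Let $R$ be the localization of $\OO_{X\times\C,(o,0)}$ at the prime ideal $\fp$ of the graph of $\gamma$. It is a regular local ring of dimension $n$, and it contains its residue field $\K$. Hence there are ideals
$$R=I_0\supset I_1\supset\dots\supset I_D=\fp^kR$$
with $\dim_\K I_j/I_{j+1}=1$ and $\fp I_j\subset I_{j+1}$. Note that $\hat f\in\fp R$.

We start with $h_i=\hat e_i$, of determinant $1$. Suppose that $h_1,\dots,h_L\in\Lambda\cap I_j$, and let $x_i\in\K$ be their classes in $I_j/I_{j+1}$. If all $x_i$ vanish, we change nothing. Otherwise we choose $i_0$ with $\ord_0x_{i_0}$ minimal. We replace $h_i$ by $h_i-(x_i/x_{i_0})h_{i_0}$ for $i\neq i_0$, and then $h_{i_0}$ by $\hat fh_{i_0}$. The new elements lie in $\Lambda\cap I_{j+1}$, and only the last operation changes the determinant.

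After $D$ steps we have $L$ elements of $\Lambda$ that satisfy (1), and whose determinant has order at most $D(w(f)-\lambda q+1)$. Row operations over the discrete valuation ring $\C\{s\}$ make their matrix triangular. One of the resulting elements, $h$, is then congruent to $\sum_{i\geq j}c_i\hat e_i$ with
$$\ord_0c_j\leq\tfrac DL(w(f)-\lambda q+1).$$
Put $\ell=v(e_j)$, and write the sum of the terms with $v(e_i)=\ell$ as $s^\beta G$, where $G$ is holomorphic and $G(\cdot,0)\neq0$. Then (2) holds. Moreover $0\leq\beta+\lfloor\lambda\ell\rfloor\leq\ord_0c_j$, which gives (3).
\end{proof}

The next lemma extracts something like a $q$-th root of $h$.

\begin{lma}\label{root}
In the situation of Lemma \ref{interp},
$$\inf_{p\in\fm\setminus\{0\}}\big(w(p)-\lambda v(p)\big)\leq\frac{\beta+\lambda\ell}{q}.$$
\end{lma}

\begin{proof}
Embed $X$ in some $\C^N$ with coordinates $z$. Consider the coordinates together with the finitely many elements of $\OO$ used to write $h$ as an element of $\Lambda$, and $G,h'$ as in (2). Let $f_i$ be the nonzero non-units among them, and put
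$$\varphi=\tfrac12\log\sum|f_i|^{2/v(f_i)} .$$
Then $|f_i|\leq e^{v(f_i)\varphi}$, and $\nu(\varphi)=1$ by Lemma \ref{val}. We work on $U\times\D^*$, where $U$ is a small Stein neighbourhood of $o$ on which $\varphi\leq0$, and $\D$ is a small disc. Let
$$H=|h|+|z-\gamma(s)|^ke^{\ell\varphi}.$$
The function $\log H$ is psh on $U\times\D^*$. Since $h\in\Lambda$, and by (2),
\begin{equation}\label{upper}
H\leq C\ \text{ on }\{\varphi\leq\lambda\log|s|+1\},\qquad H\leq C|s|^{-C}e^{\ell\varphi}\ \text{ everywhere}.
\end{equation}

We have $|z|\leq Ce^\varphi$, $|\gamma(s)|\geq|s|^{C}$, and $|h'|\leq C|s|^{-C}e^{(\ell+\eps)\varphi}$ for some $\eps>0$. We can therefore fix $K>\lambda$ so large that, with $\theta=\varphi-K\log|s|$, the set $\{\theta\leq0\}$ misses the graph of $\gamma$ and $|h'|\leq C|z-\gamma(s)|^ke^{\ell\varphi}$ on it. Thus
\begin{equation}\label{lower}
|s|^\beta|G|\leq CH\quad\text{on }\{\theta\leq0\}.
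\end{equation}

Put $\kappa=1-\ell/q$ and let $0<\eta<\kappa$. By subadditivity,
$$\nu\big(q^{-1}\log|G(\cdot,0)|+(\kappa-\eta)\varphi\big)\leq1-\eta<1 .$$
We extend the function $1$ from $\{s=0\}$ by the Ohsawa--Takegoshi theorem. The extension does not vanish near $(o,0)$, so after shrinking $U$ and $\D$,
\begin{equation}\label{adj}
\int_{U\times\D}|G|^{-2/q}e^{-2(\kappa-\eta)\varphi}|s|^{-2+2\eta}\,d\mu\,dV(s)<\infty .
\end{equation}
On $U\times\D^*$ we define the psh function
$$W=q^{-1}\log H+(\kappa+\eta)\varphi+b\log|s|,\qquad b=1-\beta/q-(2K+1)\eta .$$
By \eqref{lower}, on $\{-1\leq\theta\leq0\}$ the function $e^{-2W}$ is at most a constant times the integrand in \eqref{adj}. Let $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. After also removing the zero sets of the $f_i$, H\"ormander's theorem gives $\xi$ such that $g=\chi\circ\theta-\xi$ is holomorphic and
\begin{equation}\label{horm}
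\int_{U\times\D^*}|\xi|^2e^{-2W}(1+e^{2\theta})^{-\eta}\,d\mu\,dV(s)<\infty .
\end{equation}
The weight here is bounded below by a power of $|s|$. So $g$ is holomorphic on $U\times\D^*$ with at most a pole along $s=0$, and we write $g=\sum_{j\geq j_0}g_js^j$.

Fix a small $s\neq0$ for which the integral over $U$ in \eqref{horm} converges. Near $o$ we have $\xi=1-g$, and $e^{-2W}\geq C^{-1}e^{-2(1+\eta)\varphi}$ by \eqref{upper}. The last function is not $\mu$-integrable, since $\nu(\varphi)=1$. Near $\gamma(s)$ we have $\xi=-g$, and $e^{-2W}\geq C^{-1}|z-\gamma(s)|^{-2n}$ by (1). It follows that, for almost all and hence for all small $s\ne0$,
\begin{equation}\label{sep}
g(o,s)=1,\qquad g(\gamma(s),s)=0 .
\end{equation}

Next we restrict \eqref{horm} to the set $\{\lambda\log|s|\leq\varphi\leq\lambda\log|s|+1\}$. There $\xi=-g$, and by \eqref{upper} the weight is at least $C^{-1}|s|^{-2B}$, where
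$$B=\kappa\lambda+b-K\eta=1+\lambda-E,\qquad E=\frac{\beta+\lambda\ell}{q}+(3K+1)\eta>0 .$$
For fixed $z$ near $o$ this set is an annulus of fixed modulus, on which $|s|$ is comparable to $e^{\varphi(z)/\lambda}$. By Parseval's formula, $|g_j|^2e^{-2(B-j-1)\varphi/\lambda}$ is $\mu$-integrable. Lemma \ref{basic}(3) gives $(B-j-1)/\lambda\leq1+v(g_j)$, that is,
$$\lambda v(g_j)+j\geq-E .$$

Write $1-g=\sum p_js^j$. Then $\lambda v(p_j)+j\geq-E$ for all $j$, the case $j=0$ being trivial. By \eqref{sep}, all $p_j$ lie in $\fm$ and $\sum p_j(\gamma(s))s^j=1$. Hence $w(p_j)+j\leq0$ for some $j$, and for this $j$ we get $w(p_j)-\lambda v(p_j)\leq E$. Since $K$ does not depend on $\eta$, we can let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{arc}]
Take $f_0\in\fm$ with $w(f_0)<\infty$, and apply the two lemmas to $f=f_0^i$. Since $\dim\OO/\fa_t$ increases with $t$, the upper limit defining $\vol(v)$ can be computed along the multiples of $v(f_0)$. So $D/L\to T$ along a sequence of exponents $i\to\infty$, and the infimum in Lemma \ref{root} is at most $T(w(f_0)/v(f_0)-\lambda)$. Varying $f_0$, we obtain
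$$\inf_{p\in\fm\setminus\{0\}}\big(w(p)-\lambda v(p)\big)\leq T(m-\lambda).$$
Put $\delta=m-\lambda$, and choose $p$ with
$$\big(w(p)-m\,v(p)\big)+\delta\, v(p)\leq(T+\delta)\delta .$$
Both terms on the left are nonnegative, so $v(p)\leq T+\delta$ and $w(p)-m\,v(p)\leq(T+\delta)\delta$. Now $w(p)$ is an integer, and $v$ takes finitely many values below $T+1$. For small $\delta$ we must therefore have $v(p)\leq T$ and $w(p)=m\,v(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $f_1,\dots,f_k$ whose initial forms are a basis of $\bigoplus_{0<t\leq T}\fa_t/\fa_{>t}$. Put $a_i=v(f_i)$ and $\varphi=\frac12\log\sum|f_i|^{2/a_i}$. We claim that
\begin{equation}\label{green}
\log|g|\leq v(g)\varphi+O(1)\qquad\text{for all }g\in\OO\setminus\{0\}.
\end{equation}

Given an arc, let $p$ be as in Proposition \ref{arc}. It is a linear combination of those $f_i$ with $a_i\geq v(p)$, plus some $p'\in\fa_{>T}$. As $w(p')>mT\geq w(p)$, one of these $f_i$ has $w(f_i)\leq w(p)\leq ma_i$. So for every arc,
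$$w(g)\geq v(g)\min_i w(f_i)/a_i .$$
Now take a resolution. At a point above $o$, choose coordinates $\zeta$ in which $g$ and the $f_i$ are monomials times units, and in which the exceptional set lies in $\{\zeta_1\cdots\zeta_n=0\}$. The arcs $\zeta_j=s^{k_j}$ give an inequality between two continuous homogeneous functions of $(k_j)$. It holds for all positive integers $k_j$, and hence for all positive reals. Taking $k_j=-\log|\zeta_j|$ and using compactness of the fibre above $o$, we obtain \eqref{green}.

Let $g\ne0$ with $v(g)>(n+1)T$. For small $\eta,\eps>0$ we have $b:=v(g)+1-\eta\geq(n+1+\eps)T$. We apply Skoda's theorem with
$$\phi_i=(T-a_i)\varphi,\qquad \varrho=e^{-2(b-(n+1+\eps)T)\varphi}\mu .$$
Here $\Phi=T\varphi+O(1)$, because $\sum|f_i|^2e^{-2a_i\varphi}$ lies between two positive constants. The hypothesis of the theorem holds, since $|g|^2e^{-2b\varphi}\leq Ce^{-2(1-\eta)\varphi}$ by \eqref{green} and $\nu(\varphi)=1$. We get $g=\sum f_ih_i$ with $|h_i|^2e^{-2(b-a_i)\varphi}$ $\mu$-integrable. By Lemma \ref{basic}(3),
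$$v(f_ih_i)\geq b-1=v(g)-\eta .$$
The values of $v$ are discrete, so $v(f_ih_i)\geq v(g)$ if $\eta$ was chosen small enough. The initial form of $g$ is therefore a sum of products of elements of smaller degree. The theorem follows by induction on the degree.
\end{proof}

\section{From holomorphic to plurisubharmonic functions by Bergman kernels}\label{sec:bergman}

We now adapt Demailly's approximation \cite{D92} to show that $v$ determines $\nu$.

\begin{prop}\label{type}
Let $\varphi=\max_i a_i^{-1}\log|f_i|$, with finitely many $f_i\in\fm$ and $a_i>0$. Suppose that $\nu(\varphi)\geq1$ and that \eqref{green} holds. Then $\nu(u)=\sigma(u,\varphi)$ for all psh $u$, and $\nu$ is additive on psh functions.
\end{prop}

\begin{proof}
Monotonicity gives $\nu\geq\sigma(\cdot,\varphi)$. For the converse we may assume $\nu(u)>0$. Choose $z_1,\dots,z_n\in\OO$ with $dz=dz_1\wedge\dots\wedge dz_n\not\equiv0$, and write $\omega=(P/Q)\,dz^{\otimes r}$ with $P,Q\in\OO$. Let $U$ be a small Stein neighbourhood of $o$. Let $Z$ be the zero set of a nonzero function that vanishes on the singular locus and on the zeros of $PQ\,dz$.

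Let $\mathcal H_k$ be the Hilbert space of holomorphic functions in $L^2(U,e^{-2ku}\mu_X)$. For $x\in U\setminus Z$, we apply the Ohsawa--Takegoshi theorem $n$ times, with the functions $z_i-z_i(x)$. This gives
$$|Q(x)|e^{ku(x)}\leq C\sup\{|g(x)|:g\in\mathcal H_k,\ \|g\|\leq1\}.$$
By Lemma \ref{basic}, every $g\in\mathcal H_k$ satisfies $v(g)\geq t_k:=k\nu(u)-1-\nu(\psi)$, and $t_k>0$ for large $k$. By the open mapping theorem, the elements of the unit ball of $\mathcal H_k$ are combinations of fixed generators of $\fa_{t_k}$, with uniformly bounded coefficients near $o$. So \eqref{green} yields
\begin{equation}\label{loss}
ku+\log|Q|\leq t_k\varphi+C_k\qquad\text{near $o$, off }Z.
\end{equation}

It remains to remove $Q$. We work on a resolution, in coordinates $\zeta$ in which $Q$ and the equation of $Z$ are monomials times units. For a point $y$ with $\varphi(y)>-\infty$, put $\rho=e^{(\max a_i)\varphi(y)}$. On the polydisc of radius $\rho$ about $y$ we have $\varphi\leq\varphi(y)+C$. This polydisc contains a torus centred at $y$, with radii $\rho$ or $\rho/4$, on which all $|\zeta_j|\geq\rho/4$. By the maximum principle and \eqref{loss},
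$$ku(y)\leq(t_k-C)\varphi(y)+C_k',$$
with $C$ independent of $k$. Letting $k\to\infty$ gives $\sigma(u,\varphi)\geq\nu(u)$. The last claim holds because $\nu$ is subadditive and $\sigma(\cdot,\varphi)$ is superadditive.
\end{proof}

\section{Tangent cones and Kiselman's directed Lelong number}\label{sec:cone}

Consider a weighted embedding $X\subset\C^N$. Let $v_a(g)$ be the largest weighted order of a power series representing $g\in\OO$. The associated graded algebra is $\C[X_0]$, it has dimension $n$, and
\begin{equation}\label{va}
\log|g|\leq v_a(g)\varphi_a+O(1).
\end{equation}
We assume that $X_0$ is reduced and irreducible, so that $v_a$ is a valuation. To compare integrals on $X$ and on $X_0$ we put both in a family. Since $a$ may be irrational, the family needs several parameters.

Fix a finite set $\mathcal F$ of power series. We require it to contain equations of $X$ whose initial forms generate the ideal of $X_0$. Whenever an element of $\OO$ is under discussion, we include in $\mathcal F$ a representative of largest weighted order. The positive weight vectors that give the same initial forms as $a$ for all of $\mathcal F$ fill a neighbourhood of $a$ in a rational subspace. Hence $a=\sum_{i=1}^pb_ia^{(i)}$, where $b_i>0$ and the $a^{(i)}$ are positive integer vectors of this kind. For $s\in\C^p$ put
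$$\delta_s(y)_j=y_j\prod_i s_i^{a^{(i)}_j}.$$
For $F\in\mathcal F$, the series $F(\delta_sy)$ is a monomial in $s$ times a series $\tilde F(y,s)$, and $\tilde F(y,0)$ is the initial form of $F$.

Let $\XX$ be the germ at $0$ of the closure of $\{(y,s):s\in(\C^*)^p,\ \delta_sy\in X\}$. Its fibre over $s=0$ is a complex subspace of $X_0$ of dimension at least $n$, and so it equals $X_0$. In particular, at regular points of $X_0$ the space $\XX$ is smooth and $s$ is a submersion.

Number the coordinates so that $dz=dz_1\wedge\dots\wedge dz_n\not\equiv0$ on $X_0$. Then $dz\not\equiv0$ on nearby fibres, and hence on $X$. Write $\omega=(P/Q)\,dz^{\otimes r}$, include $P$ and $Q$ in $\mathcal F$, and let $\tilde\omega=(\tilde P/\tilde Q)\,dy^{\otimes r}$, regarded as a form along the fibres. Near a regular point of $X_0$, the divisor of $\tilde\omega$ is supported in $\{s_1\cdots s_p=0\}$ and does not contain $X_0$, so it is zero. Thus $\tilde\omega$ restricts to a nowhere vanishing form $\omega_0$ on $(X_0)_\reg$. It is homogeneous of degree $rA$, where
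$$A=a_1+\dots+a_n+(v_a(P)-v_a(Q))/r .$$
Put $\mu_0=|\omega_0|^{2/r}$. If $X_0$ is log terminal, homogeneity shows that $A=c_{X_0}(\varphi_a)$, in agreement with the introduction.

\begin{lma}\label{down}
Suppose that $\mu_0$ has finite mass near $0$. Then $X_0$ is normal. Let $g\in\OO\setminus\{0\}$ have initial form $G$, and let $b,c\geq0$. If $|G|^{-2c}e^{-2b\varphi_a}$ is $\mu_0$-integrable, then $|g|^{-2c}e^{-2b\varphi_a}$ is $\mu_X$-integrable.
\end{lma}

\begin{proof}
We use the one-parameter family $\XX'$ constructed in the same way from $a^{(1)}$ alone. It is normal. Indeed, it is normal off $s=0$, so a weakly holomorphic germ $F$ becomes holomorphic after multiplication by some $s^k$. If $k\geq1$, then $s^kF$ vanishes on the reduced fibre $X_0$, so it is divisible by $s$ and $k$ can be lowered.

By the Ohsawa--Takegoshi theorem, a bounded holomorphic function on $(X_0)_\reg$ near $0$ extends to $\XX'$. So $X_0$ is normal at $0$, and by homogeneity everywhere.

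For the second claim we extend $1$ with the weight $c\log|\tilde g|+b\varphi_a(y)$. The extension does not vanish near $0$. By Fubini's theorem, $|\tilde g|^{-2c}e^{-2b\varphi_a}$ is integrable near $y=0$ on some fibre with $s\neq0$. The linear map $\delta_s$ identifies this fibre with $X$ and changes $\varphi_a$ by a bounded function.
\end{proof}

\begin{lma}\label{up}
Let $g\in\fm\setminus\{0\}$ have initial form $G$. There is a resolution $Y_0\to X_0$ with the following property. At each point above $0$ there are coordinates $\zeta$ in which
$$\mu_0\asymp\prod|\zeta_j|^{2\beta_j-2}dV,\qquad |G|\asymp\prod|\zeta_j|^{\gamma_j},$$
and such that for each $j$, each small $\eps\geq0$ and all large $t$,
\begin{equation}\label{mass}
\mu_X\big\{\varphi_a\leq-t,\ |g|\leq Ce^{-(v_a(g)+\gamma_j\eps)t}\big\}\geq C^{-1}e^{-2(A+\beta_j\eps)t}.
\end{equation}
\end{lma}

\begin{proof}
Take a resolution of $\XX$ on which the functions $s_i,\tilde P,\tilde Q,\tilde g$ and the form $dy\wedge ds_1\wedge\dots\wedge ds_p$ are locally monomials times units. This is already the case at a general point of $X_0$, and we choose the resolution to be an isomorphism there. The strict transform $Y_0$ of $X_0$ is then a stratum of a normal crossing divisor.

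At a point of $Y_0$ we have coordinates $(\zeta_1,\dots,\zeta_n,\hat s_1,\dots,\hat s_p)$ with $Y_0=\{\hat s=0\}$ and $s_i=\hat s_i\zeta^{k_i}$, for some multi-indices $k_i$. The monomials belonging to $\tilde P$, $\tilde Q$, $\tilde g$ and $dy\wedge ds$ involve only $\zeta$. Since
$$d\zeta\wedge\bigwedge_i\frac{d\hat s_i}{\hat s_i}=d\zeta\wedge\bigwedge_i\frac{ds_i}{s_i},$$
we get $|\tilde\omega|^{2/r}\asymp\prod|\zeta_j|^{2\beta_j-2}dV(\zeta)$ and $|\tilde g|\asymp\prod|\zeta_j|^{\gamma_j}$. These estimates hold on $Y_0$, and uniformly on the fibres over $(\C^*)^p$.

Take $s_i=e^{-b_it}$, so that $\delta_sy=(e^{-a_it}y_i)_i$. Then $\delta_s^*\mu_X=e^{-2At}|\tilde\omega|^{2/r}$, $g\circ\delta_s=e^{-v_a(g)t}\tilde g$ and $\varphi_a\circ\delta_s\leq-t$. If $\eps$ is small, the fibre over $s$ contains the graph $\hat s_i=s_i\zeta^{-k_i}$ over a product of annuli on which $|\zeta_j|\asymp e^{-\eps t}$ and $|\zeta_l|\asymp1$ for $l\neq j$. The image of this graph in $X$ gives \eqref{mass}.
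\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Suppose that $\nu=\nu_\psi$ is additive. By Theorem \ref{main} there are $f_1,\dots,f_N\in\fm$ whose initial forms generate $\gr_v\OO$. Put $a_i=v(f_i)$. Modulo any $\fa_t$, and hence modulo any power of $\fm$, each $g\in\OO$ is a polynomial in the $f_i$ of weighted order at least $v(g)$. So the $f_i$ generate $\fm$ and define a weighted embedding with $v_a=v$. Its cone $X_0$ is reduced and irreducible, since $\gr_v\OO$ is a domain. By Lemma \ref{val}, \eqref{va} and Proposition \ref{type}, we have $\nu=\sigma(\cdot,\varphi_a)$.

We next bound $A$. The map $(z_1,\dots,z_n)$ sends $\{\varphi_a\leq-t\}$ into a polydisc of volume $Ce^{-2(a_1+\dots+a_n)t}$. Like every analytic map on a compact semianalytic set, it has a bounded number of isolated points in its fibres. Since $|Q|^{2/r}\mu_X=|P|^{2/r}|dz|^2$, it follows from \eqref{va} that $|Q|^{2/r}e^{-2b\varphi_a}$ is $\mu_X$-integrable for all $b<A+v(Q)/r$. Lemma \ref{basic} gives $b\leq1+v(Q)/r+\nu(\psi)$, and so
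$$A\leq1+\nu(\psi)=1+\sigma(\psi,\varphi_a).$$

Let $g\in\fm\setminus\{0\}$ and $0<c<1/v(g)$. For small $\eta>0$ the function $|g|^{-2c}e^{-2(1-cv(g)-\eta)\varphi_a}$ is $\mu$-integrable, and $\psi\leq-(\nu(\psi)-\eta)t+C$ on $\{\varphi_a\leq-t\}$. Hence
$$\int_{\{\varphi_a\leq-t\}}|g|^{-2c}d\mu_X\leq C_\eta\, e^{-2(A-cv(g)-2\eta)t}.$$
Comparing this with \eqref{mass} for a fixed $\eps>0$, and letting $\eta\to0$, we find $\beta_j\geq c\gamma_j$. Therefore
\begin{equation}\label{exp}
\beta_j\geq\gamma_j/v(g).
\end{equation}

First choose $g$ so that $G$ vanishes on the singular locus of $X_0$. If $\gamma_j>0$, then $\beta_j>0$ by \eqref{exp}. If $\gamma_j=0$, a general point of $\{\zeta_j=0\}$ maps to $(X_0)_\reg$, and so $\beta_j\geq1$. Thus $\mu_0$ has finite mass, and $X_0$ is log terminal by Lemma \ref{down}. For arbitrary $g$ we now know that all $\beta_j$ are positive. Then \eqref{exp} shows that $|G|^{-2c}$ is $\mu_0$-integrable for $c<1/\deg G$. This means $\alpha\geq1$, so the embedding is special.

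Conversely, take a special embedding, and let $g\in\fm\setminus\{0\}$ have initial form $G$ of degree $d$. For $0\leq c<1/d$ the function $|G|^{-2c}$ is $\mu_0$-integrable. By homogeneity this forces $cd<A$, so $A\geq1$. Homogeneity also shows that $|G|^{-2c}e^{-2b\varphi_a}$ is integrable when $b\geq0$ and $b+cd<A$. By Lemma \ref{down}, $\psi=(A-1)\varphi_a$ is a weight and $\nu_\psi(\log|g|)\leq v_a(g)$. The same lemma and \eqref{mass} with $\eps=0$ give
\begin{equation}\label{cA}
c_X(\varphi_a)=A,
\end{equation}
so $\nu_\psi(\varphi_a)=1$. By \eqref{va} it follows that $\nu_\psi(\log|g|)=v_a(g)$, and Proposition \ref{type} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kis}]
Kiselman's number of $\log|z_i|$ is $a_i$, so the condition is necessary by Lemma \ref{basic}(4). Conversely, here $X_0=\C^n$ and $A=\sum a_i$. If $\min a_i\geq1$, a weighted homogeneous polynomial of degree $d$ vanishes to order at most $d$ at $0$. Skoda's inequality gives $\alpha\geq1$, and Theorem \ref{class} applies.
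\end{proof}

\begin{ex}\label{sharp}
For $a=(1,\dots,1,b)$ with $b\geq1$ we have $\vol(v)=1/b$, and a generator of degree $b$ is needed. So the order $1/\vol(v)$ in Theorem \ref{main} cannot be improved.
\end{ex}

\begin{ex}
Embed $\C^3$ in $\C^4$ as the graph of $F=z_1^2+z_2^2+z_3^2$, with weights $(2,2,2,b)$, where $b>4$. The tangent cone is $\{F=0\}\times\C$. It is the quotient of $\C^2\times\C$, with weights $(1,1,b)$, by $\pm1$ acting on the first factor. Hence $\alpha\geq1$ and $A=b+2$. The weight
$$\psi=(b+1)\max\big(\tfrac12\log|z|,\tfrac1b\log|F|\big)$$
therefore defines an additive number on $\C^3$. Its cone is singular, so it is not a Kiselman number in any coordinates on $\C^3$.
\end{ex}

\section{Minimizing valuations and Fano varieties}\label{sec:min}

Let $v$ be a minimizing valuation with $c(\fa_\bullet)=n$. We shall show directly that a multiple of $v$ is a generalized Lelong number. The first lemma is a local analogue of the lower bound of Fujita and Odaka \cite{FO} for the alpha invariant.

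\begin{lma}\label{tail}
Let $\varphi\leq0$ be a psh function satisfying \eqref{green} for this $v$. Let $g\in\fm\setminus\{0\}$ and $u=\log|g|/v(g)$. For all $\eps\geq0$ and $\eta>0$ there is $C$ such that, for large $t$,
$$\mu_X\{\varphi\leq-t,\ u\leq-(1+\eps)t\}\leq Ce^{-2(n(1+\eps)^{1/n}-\eta)t}.$$
\end{lma}

\begin{proof}
Put $d=v(g)$, $d'=(1+\eps)d$ and $\fb_t=\sum_{j\geq0}g^j\fa_{t-jd'}$, where $\fa_t=\OO$ for $t\leq0$. Since $\fb_t\subset\fa_{t/(1+\eps)}$, we have $c(\fb_\bullet)<\infty$. Let $L(t)=\dim\OO/\fa_t$. As $v$ is a valuation,
$$L_g(t):=\dim\OO/(\fa_t+g\OO)=L(t)-L(t-d),$$
and this function is increasing. Filtering by the powers of $g$, we get
$$\dim\OO/\fb_t\leq\sum_{j\geq0}L_g(t-jd')\leq\frac1{d'}\int_0^{t+d'}L_g\leq\frac{L(t+d')}{1+\eps}.$$
So $\vol(\fb_\bullet)\leq\vol(v)/(1+\eps)$, and minimality gives $c(\fb_\bullet)\geq n(1+\eps)^{1/n}$. By \eqref{green},
$$t^{-1}\log|\fb_t|\leq\max\big(\varphi,u/(1+\eps)\big)+O(1).$$
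The singularity exponent of the maximum is thus at least $n(1+\eps)^{1/n}$, and the lemma follows from Chebyshev's inequality.
\end{proof}

\begin{lma}\label{minadd}
There are $\alpha_0>0$ and a weight $\psi$ such that $\nu_\psi(\log|g|)=v(g)/\alpha_0$ for all $g\in\OO\setminus\{0\}$.
\end{lma}

\begin{proof}
There are countably many ideals $\fa_t$ with $t>0$. Each is $\fm$-primary, and is therefore generated by finitely many polynomials in the coordinates of a fixed embedding. List all these generators as $f_1,f_2,\dots$ and put
$$\varphi=\log\sum_i\eps_i|f_i|^{1/v(f_i)},$$
with $\eps_i>0$ so small that the series converges uniformly and $\varphi\leq0$. Then \eqref{green} holds.

We claim that $c_X(\varphi)=n$. The inequality $c_X(\varphi)\geq c(\fa_\bullet)=n$ follows from \eqref{green}. Suppose that $e^{-2b\varphi}$ is $\mu_X$-integrable. We apply, on a resolution, the strong openness theorem for increasing sequences \cite{GZ2,Hi}: the multiplier ideal of the limit is the union of the multiplier ideals of the terms. It shows that $e^{-2b\varphi_k}$ is integrable, where $\varphi_k$ is defined by some partial sum. With $t_0=\max_{i\leq k}v(f_i)$ we have $(t+t_0)\varphi_k\leq\log|\fa_t|+O(1)$. Hence $n\geq bt/(t+t_0)$ for all $t$, and $b\leq n$.

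Lemma \ref{basic}(4) for the zero weight, together with $v\geq C^{-1}\ord$, gives $\kappa>0$ such that $|g|^{-2\kappa/v(g)}$ is $\mu_X$-integrable for every $g\in\fm\setminus\{0\}$. Choose $K>0$ and then $\alpha_0\in(0,1)$ so that
$$\alpha_0+n/K<\kappa,\qquad n(1+\eps)^{1/n}\geq n+\alpha_0\eps\quad\text{for }0\leq\eps\leq K .$$
Then $\psi=(n-\alpha_0)\varphi$ is a weight and $\nu_\psi(\varphi)=1/\alpha_0$. For $u=\log|g|/v(g)$ with $g\in\fm\setminus\{0\}$, \eqref{green} gives $\nu_\psi(u)\geq1/\alpha_0$.

It remains to show that $e^{-2cu-2\psi}$ is $\mu_X$-integrable for $0<c<\alpha_0$. We may assume $u\leq\varphi$. For integers $t'\geq t$, consider the set where $-t-1<\varphi\leq-t$ and $-t'-1<u\leq-t'$. On it the integrand is at most $Ce^{2ct'+2(n-\alpha_0)t}$.

If $t'\leq(1+K)t$, we use Lemma \ref{tail} for the finitely many multiples $\eps\leq K$ of $\eta$. The measure of the set is at most $Ce^{-2(nt+\alpha_0(t'-t)-2\eta t)}$, so it contributes at most $Ce^{-2(\alpha_0-c-2\eta)t'}$. If $t'>(1+K)t$, the measure is at most $Ce^{-2\kappa t'}$, and the contribution is at most $Ce^{-2(\kappa-\alpha_0-n/K)t'}$. For small $\eta$ the sum over all $t\le t'$ converges.
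\end{proof}

\begin{proof}[Proof of Theorem \ref{min}]
By Lemma \ref{minadd} and Theorem \ref{main}, $\gr_v\OO$ is finitely generated. Lift a minimal set of homogeneous generators. The proof of Theorem \ref{class}, applied to $v/\alpha_0$, shows that the lifts define a weighted embedding with $v=v_a$ whose cone is log terminal. After rescaling, \eqref{cA} gives $A=c_X(\varphi_a)$. Up to bounded terms we have
$$(t+\max a_i)\varphi_a\leq\log|\fa_t|\leq t\varphi_a,$$
and hence $A=c(\fa_\bullet)=n$.

Now compare \eqref{mass} with Lemma \ref{tail} for $\varphi=\varphi_a$. For all small $\eps>0$ we obtain
$$n+\beta_j\eps\geq n\big(1+\gamma_j\eps/v(g)\big)^{1/n}.$$
Letting $\eps\to0$ gives \eqref{exp}. As before this implies $\alpha\geq1$, so the embedding is special. Theorem \ref{class} gives $\nu_{(n-1)\varphi_a}=\sigma(\cdot,\varphi_a)$, and the associated valuation is $v$. Since $\widehat V=n^n\vol(v)$, Theorem \ref{main} and Lemma \ref{basic}(4) give
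$$1\leq a_i\leq S:=(n+1)n^{2n}/\widehat V .$$

A polynomial of ordinary degree at most $k$ has weighted degree at most $Sk$. Comparing Hilbert functions, we get
$$\deg X_0\leq S^n\vol(v)=(n+1)^nn^{2n^2-n}\,\widehat V^{\,1-n}.$$
By minimality of the generators $X_0$ lies in no hyperplane. Its projective closure is thus irreducible and nondegenerate, and so has degree at least $N-n+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
Let $X$ be the spectrum of the anticanonical ring, of dimension $n=d+1$. We use the standard description of singularities of cones \cite[Sections 3.1 and 9.3]{Ko}. The cone $X$ is log terminal, and a section $G$ of $-kK_Y$ has singularity exponent $\min(1/k,\operatorname{lct}(Y;\operatorname{div}G))$ at the vertex. So, for the natural grading, the alpha invariant of the cone is $\alpha=\min(1,\alpha(Y))$.

Embed $X$ by homogeneous generators, with their degrees divided by $\alpha$ as weights. The embedding is special, with $X_0=X$ and $\vol(v_a)=\alpha^{n}(-K_Y)^d$. By Theorems \ref{class} and \ref{main}, the ring is generated in natural degrees at most $\alpha(n+1)n^n/\vol(v_a)$, which is the stated bound.
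\end{proof}

\end{document}
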